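# Number fields of every degree and signature with bounded root discriminant

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is an absolute constant $C$ such that for every $n$ there is a number field of degree $n$ with discriminant at most $C^n$ in absolute value. The field can have any prescribed signature, and its Galois closure can have group $S_n$. In particular, the least root discriminant in degree $n$ does not tend to infinity as $n$ runs through the primes.

## 1. Introduction

The root discriminant of a number field $K$ of degree $n$ is $\operatorname{rd}K=|\Delta_K|^{1/n}$. Let $E_n$ be its minimum over fields of degree $n$. The study of $E_n$ goes back to Minkowski and Scholz [Sz]. Golod and Shafarevich [GS] proved that $\liminf E_n<\infty$. Their fields lie in towers, so the degrees are very composite. It has remained open whether $E_n$ is bounded, and even whether $E_n\to\infty$ along the primes; see Odlyzko's survey [Od].

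To my knowledge, the best previous results are these.

* **Special degrees.** Martinet [Ma], Hajir–Maire [HM] and Hajir–Maire–Ramakrishna [HMR] refined the tower method, reaching $\liminf E_n<78.5$.
* **All degrees.** The bound for general $n$, and for prime $n$, is $E_n=O(n)$. It is given, for example, by $Z^n-Z-1$. For totally real fields of every degree, the bound $64n$ appears in [Di, §8.3].
* **Signatures.** Belolipetsky and Lubotzky [BL] constructed infinite families with bounded root discriminant and a fixed number of complex places. Under GRH, Wong [Wo] obtained a uniform bound along subsequences for a dense set of ratios $r_1/n$.

We settle the problem unconditionally.

**Theorem.** *There is an absolute constant $C$ with the following property. For all integers $r_1,r_2\ge0$ with $n=r_1+2r_2\ge1$, there is a number field $K$ of signature $(r_1,r_2)$ whose Galois closure has group $S_n$ and which satisfies*
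$$|\Delta_K|\le C^n .$$

By Minkowski's lower bound, this is optimal in every signature up to the value of $C$. Our constant is enormous, and we do not improve the numerical records for $\liminf E_n$.

**Method and credit.** We start from the Golod–Shafarevich method, as does Hoelscher [Ho], following Schoof [Sf]. Her construction feeds the Golod–Shafarevich inequality with many Kummer extensions while ramifying few rational primes. It does so by letting one place split completely and then treating the places above it separately. Both features have analogues here over $\mathbb Q(t)$, though we need no result from [Ho].

Golod–Shafarevich towers of curves over $\mathbb Q$ with a completely split point were recently constructed by Keller–Pagano [KP] and Chenal [Ch]. Section 3 is a variant of Chenal's construction, with the same branch points and the same count of relations. We prove it in the form we need.

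The new part is the passage from this tower to number fields of arbitrary degree. On a cover of degree $m=2^j$, the point $\infty$ splits into $m$ rational points. We construct a function $w$ of bounded size whose pole orders at these points add up to a prescribed $n$ comparable to $m$ (Section 4). We then show that a fibre of $w$ over a rational number of bounded height is irreducible and has bounded root discriminant (Section 5). The irreducibility proof is a version of the method of Runge, Sprindžuk [Sp] and Bombieri [Bo] that is uniform in the tower. Section 6 arranges the signature and the Galois group.

## 2. Quoted results

Constants never depend on $m$ or $n$. We use standard facts about étale covers, Néron models and rigid GAGA, together with the following theorems.

1. **Golod–Shafarevich** [NSW, 3.9.7]. A pro-2 group with $d\ge1$ generators and at most $d^2/4$ relations, all in the Frattini subgroup of the free group, is infinite.
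2. **Specialization** [SGA1, XIII, §2]. Let $U$ be $\mathbb P^1$ minus finitely many integers that are distinct modulo an odd prime $\ell$. Specialization identifies the pro-2 fundamental groups of $U_{\overline{\mathbb Q}}$ and $U_{\overline{\mathbb F}_\ell}$ based at $\infty$. Inertia at $\ell$ acts trivially on them.
3. **Bost's bound** [GR, Cor. 8.4 and §2.3]. The stable Faltings height of an abelian variety of dimension $\gamma$, in Faltings's normalization, is at least $-\frac\gamma2\log(2\pi^2)$.
4. **Šidák's inequality** [Si]. The standard Gaussian measure of an intersection of symmetric slabs is at least the product of their measures.
5. **Blichfeldt–van der Corput.** A symmetric convex body $\mathcal B\subset\mathbb R^\gamma$ contains at least $\operatorname{vol}\mathcal B/(2^\gamma\operatorname{covol}\Lambda)$ points of a lattice $\Lambda$.
6. **Pajor's lemma** [Pa]. A finite family $\mathcal F$ of sets shatters at least $|\mathcal F|$ sets. A set is *shattered* if each of its subsets is its intersection with a member of $\mathcal F$.
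7. **Places of given degree** [St, Cor. 5.2.10]. A function field of genus $\gamma$ with full constant field $\mathbb F_q$ has a place of every degree at least $4\gamma+3$.
8. **Jordan's theorem** [Wi, 13.9]. A primitive subgroup of $S_n$ containing a cycle of prime length at most $n-3$ contains $A_n$.

## 3. The tower

Fix a sufficiently large power of two $N$, and put
$$f(t)=\prod_{i=1}^N(t-i)(t-i-8N),\qquad x=1/t .$$

**Proposition 3.1.** *For every power of two $m$ there is a Galois extension $F/\mathbb Q(t)$ of degree $m$, regular over $\mathbb Q$, in which the integral closure $R$ of $\mathbb Z[t]$ has these properties.*

*(a) $R[1/f]$ is étale over $\mathbb Z[t,1/f]$.*

*(b) $R\otimes_{\mathbb Z[t]}\mathbb Z((x))\cong\mathbb Z((x))^m$ as $\mathbb Z((x))$-algebras.*

*(c) For each prime $q>9N$, the ring $R[1/f]/(q)$ is a domain. Its fraction field has full constant field $\mathbb F_q$ and genus at most $Nm$.*

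*Proof.* Let $U=\mathbb P^1_{\mathbb Q}\setminus\{f=0\}$. Let $\Pi$ be the maximal pro-2 quotient of $\pi_1(U_{\overline{\mathbb Q}},\infty)$, which has $2N-1$ generators $\xi_i$. Let $\Phi$ be the pro-2 group $\langle h_1,\dots,h_N\mid h_i^2\rangle$.

*Step 1: covers that split on a 2-adic affinoid.* We use Harbater's patching [Ha] over $\mathbb C_2$. The discs $D_i=\{|t-i|\le|N|\}$, $1\le i\le N$, are disjoint. Let $Y$ be the complement in $\mathbb P^1$ of the corresponding open discs. It is a connected affinoid containing $\{|x|<1\}$.

The connected double cover $y^2=(t-i)(t-i-8N)$ of $D_i$ splits over $D_i\cap Y$, because the binomial series for $\sqrt{1-8N/(t-i)}$ converges there. Fix these splittings.

Let $H$ be a finite quotient of $\Phi$ dominating $\Phi^{\rm ab}=(\mathbb Z/2)^N$. Induce the $i$-th double cover from $\langle h_i\rangle$ to $H$, and glue the results to $H\times Y$. The resulting $H$-cover of $\mathbb P^1$ is connected because the $h_i$ generate $H$. It is algebraic by rigid GAGA.

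These pointed covers are compatible as $H$ varies. They define a surjection $\theta:\Pi\to\Phi$, and every cover obtained from a finite quotient of $\Phi$ splits over $Y$.

*Step 2: descent to $\mathbb Q$.* The rational base point gives an action of $G_{\mathbb Q}$ on $\Pi$. Let $\Gamma$ be its image. The punctures are rational, so $\Gamma$ acts trivially on the Frattini quotient of $\Pi$. Hence $\Gamma$ is a pro-2 group.

By specialization, the action is unramified outside $\infty$ and the set $S$ of primes at most $9N$. Kummer theory shows that $\Gamma$ has at most $|S|+1$ generators $\gamma_j$.

Let $G_\infty$ be the quotient of $\Phi$ by the relations $\theta(\gamma_j(\xi_i)\xi_i^{-1})$. It has $N$ generators and at most
$$N+(2N-1)(|S|+1)=O(N^2/\log N)$$
relations, all in the Frattini subgroup. For large $N$ it is infinite, and so it has a quotient $G$ of order $m$.

The map $\Pi\to G$ is $G_{\mathbb Q}$-invariant. It therefore extends to $\pi_1(U)=\pi_1(U_{\overline{\mathbb Q}})\rtimes G_{\mathbb Q}$, trivially on $G_{\mathbb Q}$. This gives a regular $G$-extension $F/\mathbb Q(t)$, unramified on $U$, in which $\infty$ splits completely.

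*Step 3: there is no vertical ramification.* Choose a generator $u$ of $F/\mathbb Q(t)$ that is integral over $\mathbb Z[1/(t-1)]$. Expand it in $\mathbb Q[[x]]$ at a point above $\infty$. We claim that its coefficients are $\ell$-adically bounded for every prime $\ell$.

For $\ell=2$, the cover splits over $Y$, so $u$ is a bounded analytic function on $|x|<1$.

For odd $\ell$, put $E=\mathbb Q_\ell(\ell^{1/m})$. By Abhyankar's lemma, $FE/E(t)$ is unramified at the Gauss valuation. By purity, the normalization of $\mathbb P^1_{\mathcal O_E}$ in $FE$ is étale away from $f=0$. This divisor misses the section $\infty$, over which the cover splits. By Hensel's lemma the cover splits over $\mathcal O_E[[x]]$. Thus $u\in\mathcal O_E[[x]]$, proving the claim.

It follows that $F$ embeds in $\operatorname{Frac}\mathbb Z_\ell[[x]]$. The valuation ring $\mathbb Z_\ell[[x]]_{(\ell)}$ has uniformizer $\ell$, and its residue field $\mathbb F_\ell((x))$ is separable over $\mathbb F_\ell(x)$. Hence the Galois extension $F/\mathbb Q(t)$ is unramified at the $\ell$-adic Gauss valuation, for every $\ell$.

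By purity, the normalization of $\mathbb P^1_{\mathbb Z}$ in $F$ is étale away from $f=0$. This gives (a). The cover splits along $\infty$, hence over $\mathbb Z[[x]]$, which gives (b). Part (c) follows from specialization and the tame Riemann–Hurwitz formula. ∎

### Sheets and norms

Let $X$ be the smooth projective curve with function field $F$. Index the factors in (b) by a set $\Sigma$ of $m$ *sheets*. Each $u\in R$ has expansions
$$u_g=\sum_i c_{g,i}(u)\,t^i\in\mathbb Z((1/t)),\qquad g\in\Sigma .$$
Each map $u\mapsto u_g$ is injective. Write $\deg_g u$ for the largest exponent occurring in $u_g$.

Over $\mathbb C$ the cover is trivial above $|t|>9N$, and the series $u_g$ converge there to the branches of $u$. Put $\rho=20N$ and
$$\|u\|=\max_{P\in X(\mathbb C),\ |t(P)|\le\rho}|u(P)|=\max_g\max_{|t|=\rho}|u_g(t)| .$$
This norm is submultiplicative. The Galois group preserves it and permutes the sheets transitively. Define
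$$V_k=\{u\in R:\deg_gu\le k\text{ for all }g\},\qquad V_k(T)=\{u\in V_k:\|u\|\le T\}.$$

Cauchy's inequality and the maximum principle give
$$|c_{g,i}(u)|\le\|u\|\rho^{-i},\qquad |u_g(t)|\le\|u\|(|t|/\rho)^{\deg_gu}\quad(|t|\ge\rho).\tag{1}$$
An element of $R$ is determined by its coefficients $c_{g,i}$ with $i\ge0$, because a regular function on $X$ with a zero is zero.

Now let $P:R\to\overline{\mathbb Q}_\ell$ be a point, and put $\tau=t(P)$. If $|\tau|\le1$, then $|u(P)|\le1$ for all $u\in R$, by integrality. If $|\tau|>1$, then by (b) there is a unique $g$ such that $u(P)=u_g(\tau)$ for all $u$. We then say that $P$ *lies on sheet $g$*. Conversely, every pair $(g,\tau)$ with $|\tau|>1$ defines a point. In all cases
$$|u(P)|\le\max(1,|\tau|)^k\qquad(u\in V_k,\ k\ge0).\tag{2}$$

Finally, if $h\in\mathbb Z[t]$ has coprime coefficients, then
$$R[1/h]\cap R_{\mathbb Q}=R .\tag{3}$$
Indeed, $R$ is normal, and no height-one prime contains both $h$ and a prime number.

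**Lemma 3.2.** *For $u\in V_k$ and $\nu\ge0$, put $u^{[\nu]}=\dfrac{f^\nu}{\nu!}\dfrac{d^\nu u}{dt^\nu}$. Then*
$$u^{[\nu]}\in R,\qquad \deg_gu^{[\nu]}\le\deg_gu+2N\nu,\qquad \|u^{[\nu]}\|\le2^k(2\rho)^{2N\nu}\|u\| .$$

*Proof.* Divided derivatives extend to étale algebras, so $u^{[\nu]}\in R[1/f]$. Puiseux expansions at the roots of $f$ show that $u^{[\nu]}\in R_{\mathbb Q}$. Now apply (3). The degree bound is clear. The norm bound is Cauchy's estimate on unit discs centred on $|t|=\rho$, together with (1). ∎

## 4. Functions of bounded size

**Proposition 4.1.** *Let $k>5N$. If $T$ is sufficiently large in terms of $k$, then for every $m$,*
$$|V_k(T)|\ge T^{(k-5N)m}.$$

*Proof.* Put $j=k-2N$ and $H=1+4t^{2j+1}$. Let $X'\to X$ be the double cover $y^2=H$, with involution $\sigma$. It is branched at $(2j+2)m$ points, including those above $\infty$. So $X'$ is geometrically connected, has a rational point, and has genus $\gamma\ge jm$.

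*A lattice of differentials.* Let $\Lambda\subset H^0(X',\Omega^1)$ be the lattice of invariant differentials on the Néron model of the Jacobian. Give $\Lambda_{\mathbb R}$ the Euclidean norm
$$|\omega|^2=\frac{\sqrt{-1}}2\int_{X'(\mathbb C)}\omega\wedge\bar\omega .$$
Then $-\log\operatorname{covol}\Lambda$ is the Faltings height of the Jacobian over $\mathbb Q$, which is at least its stable height. By Bost's bound,
$$\operatorname{covol}\Lambda\le5^\gamma .$$

*From differentials to functions.* The element $(1+y)/2$ is a root of $Z^2-Z-t^{2j+1}$, whose discriminant is $H$. Hence
$$R'=R\bigl[1/(fH),\,(1+y)/2\bigr]$$
is étale over $\mathbb Z[t,1/(fH)]$, and so is smooth over $\mathbb Z$. By the Néron mapping property, the Abel–Jacobi map extends to $\operatorname{Spec}R'$. Each $\omega\in\Lambda$ therefore has the form $\phi\,dt$ with $\phi\in R'$. Put
$$u^+=f\cdot(\phi+\sigma\phi),\qquad u^-=fy\cdot(\phi-\sigma\phi).$$
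These lie in $R[1/(fH)]$, and together they determine $\omega$.

At a finite point with ramification index $e$ over the $t$-line, $\phi$ has a pole of order at most $e-1$. So $f\phi$ is regular above the roots of $f$. Above the roots of $H$, the function $y\phi$ is regular. So is $\phi+\sigma\phi$, since its order there is even. By (3), $u^\pm\in R$.

Above $\infty$ we have $\phi=O(|t|^{-3/2})$. Thus $u^+\in V_{2N-1}$ and $u^-\in V_k$.

*A volume estimate.* Extend $\omega\mapsto u^\pm$ linearly, and let
$$\mathcal B=\{\omega\in\Lambda_{\mathbb R}:\|u^+\|\le1,\ \|u^-\|\le1\}.$$
Unit discs centred on $|t|=3\rho/4$ contain no branch point. By the mean value inequality, every branch of $\phi$ is bounded by $|\omega|$ on this circle. So the real linear form $\omega\mapsto\rho^ic_{g,i}(u^\pm)$ has norm $O_k((4/3)^i)$.

The body $\mathcal B$ contains the intersection of the slabs
$$|\rho^ic_{g,i}(u^\pm)|\le\tfrac17(6/7)^{k-i}\qquad(g\in\Sigma,\ i\le k).$$
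Such a slab has Gaussian measure at least $\Pr(|Z|\le c(7/8)^i)$, where $Z$ is a standard normal variable and $c=c(k)>0$. The product of these probabilities over $i\le k$ converges to some $c'=c'(k)\in(0,1)$. Lebesgue measure dominates Gaussian measure, so Šidák's inequality gives
$$\operatorname{vol}\mathcal B\ge (c')^{2m}\ge (c')^\gamma .$$

*Counting.* For $T\ge10/c'$ we obtain
$$|\Lambda\cap T\mathcal B|\ge(c'T/10)^\gamma\ge(c'T/10)^{(k-2N)m}.$$
By (1), at most $(2T+1)^{2Nm}$ values of $u^+$ occur. Hence
$$|V_k(T)|\ge(c'T/10)^{(k-2N)m}(3T)^{-2Nm},$$
which is at least $T^{(k-5N)m}$ for large $T$. ∎

The next lemma is what frees the degree from being a power of two.

**Lemma 4.2.** *There are positive integers $\kappa$ and $A$, with $\kappa$ even, such that the following holds. For every $m$ and every integer $0\le\alpha\le m$, some $v\in V_{\kappa+1}(A)$ has $\deg_gv=\kappa+1$ on exactly $\alpha$ sheets.*

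*Proof.* Put $k=100N$. Fix a large integer $T$ and put $Q=2T+1$. An element of $V_k(T)$ is determined by its $k+1$ coefficient vectors
$$(c_{g,i})_{g\in\Sigma}\in\{-T,\dots,T\}^\Sigma,\qquad 0\le i\le k .$$
So there are a level $i$ and at least $|V_k(T)|^{1/(k+1)}$ elements that agree at all levels above $i$ and are pairwise distinct at level $i$. Let $\mathcal F$ be the set of their vectors at level $i$. For large $T$, Proposition 4.1 gives
$$|\mathcal F|\ge T^{0.9m}\ge2^mQ^{3m/4}.$$
After multiplication by $t^{k-i}$, each difference of two members of $\mathcal F$ is the vector of $t^k$-coefficients of an element of $V_k(2\rho^kT)$.

Identify the members of $\mathcal F$ with their graphs in $\Sigma\times\{-T,\dots,T\}$. A shattered set is the graph of the restriction of some $a^0\in\mathcal F$ to some $I\subset\Sigma$. There are fewer than $2^mQ^{3m/4}$ such partial graphs with $|I|<3m/4$. By Pajor's lemma, one with $|I|\ge3m/4$ is shattered. Thus every subset of $I$ has the form $I\cap\operatorname{supp}(a-a^0)$ with $a\in\mathcal F$.

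At least $2^mQ^{m/2}$ members of $\mathcal F$ agree outside $I$. Fewer than $2^mQ^{m/2}$ vectors differ from a given vector in fewer than $m/2$ places. So some difference $a'-a''$ of members of $\mathcal F$ has support $I'\subset I$ with $|I'|\ge m/2$.

The coordinatewise products $(a'-a'')(a-a^0)$ now realize every subset of $I'$ as a support. Put $T'=(2\rho^kT)^2$. For each $\alpha\le m/2$, we have found $v\in V_{2k}(T')$ with degree $2k$ on exactly $\alpha$ sheets. The element
$$\prod_{c\in\mathbb Z,\ 0<|c|\le T'}(v-ct^{2k})\in V_{4kT'}$$
has bounded norm, and it has degree $4kT'$ on exactly the other $m-\alpha$ sheets. Take $\kappa=4kT'$ and multiply by suitable powers of $t$. ∎

## 5. A uniform specialization theorem

**Proposition 5.1.** *Given positive integers $k$ and $T$, there is $p_0>\max(k,T)$ such that the following holds for every $m$.*

*Let $w\in V_k(T)$ have degree $e_g\ge1$ and leading coefficient $c_g$ on each sheet $g$. Put $n=\sum_ge_g$ and $L=\operatorname{lcm}_g|c_g|$. Let $p\ge p_0$ be prime, and put*
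$$K=R_{\mathbb Q}/(pLw-1).$$
*Then:*

*(i) $K\otimes\mathbb Q_p\cong\prod_g\mathbb Q_p[Z]/(Z^{e_g}-pLc_g)$;*

*(ii) $K$ is a number field of degree $n$;*

*(iii) $\operatorname{rd}K$ is bounded in terms of $k$, $T$ and $p$ only.*

*Proof.* By (1), $|c_g|\le T$. So $L$ divides $T!$ and $p\nmid L$. The function $w$ has $n$ poles, counted with multiplicity, so $\dim_{\mathbb Q}K=n$. Below, a *zero* means a zero of $pLw-1$.

*Step 1: primes dividing $pL$.* Let $\ell\mid pL$. An $\ell$-adic zero $P$ has $|w(P)|>1$, so it lies on some sheet $g$. The zeros on that sheet correspond to the roots in $|x|<1$ of
$$W_g=x^{e_g}(1-pLw_g)=x^{e_g}-pL(c_g+O(x))\in\mathbb Z[[x]].$$
The Weierstrass polynomial of $W_g$ over $\mathbb Z_\ell$ has degree $e_g$. Thus
$$[\mathbb Q_\ell(P):\mathbb Q_\ell]\le k\qquad(\ell\mid pL).\tag{4}$$

For $\ell=p$ this polynomial is Eisenstein. We obtain $n$ distinct zeros, so all zeros are simple, and $K\otimes\mathbb Q_p$ has exactly one field factor for each sheet. A root $\xi$ satisfies $\xi^{e_g}=pLc_g\epsilon$ with $\epsilon$ a principal unit. Since $p>e_g$, the unit $\epsilon$ is an $e_g$-th power. This proves (i).

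*Step 2: the size of $\tau=t(P)$ at a zero.* At the prime $p$, Step 1 gives
$$p^{1/k}\le|\tau|\le p .$$

At a prime $\ell\ne p$ we have $|\tau|\le|L|^{-2}$. Otherwise $P$ lies on a sheet $g$ with $|c_g\tau|>|L|^{-1}\ge1$. The leading term of $w_g$ then dominates, giving $|w(P)|>|L|^{-1}$. This contradicts $w(P)=1/(pL)$.

Over $\mathbb C$, (1) gives $|w_g(t)|\ge|t|^{e_g-1}(|t|-2T)$ for $|t|\ge2\rho$. So $|\tau|\le2\rho+2T+1$.

Now regard a zero $P$ as a closed point of $X$. Normalize the absolute values of its residue field to extend the usual ones on $\mathbb Q$. By (1) and (2),
$$\prod_{\ell\le\infty,\ \ell\ne p}\ \max_{v\mid\ell}|u(P)|_v\le\|u\|\,C_1^{\,j}\qquad(u\in V_j,\ j\ge0),\tag{5}$$
where $C_1=(2\rho+2T+1)(T!)^2$ does not depend on $p$.

*Step 3: irreducibility.* Suppose that $K$ is not a field. By Step 1, its field factors partition the sheets. So there is a closed zero $P$ whose $p$-adic conjugates are exactly the zeros on a set $B$ of sheets with $1\le|B|\le m/2$.

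By Proposition 4.1, there is an absolute integer constant $T_0$ such that
$$|V_{20N}(T_0)|\ge T_0^{15Nm}>(2T_0+1)^{(20N+1)m/2}.$$
Two elements of $V_{20N}(T_0)$ therefore have the same coefficients $c_{g,i}$ for all $g\in B$ and $i\ge0$. Their difference is a nonzero $a\in V_{20N}(2T_0)$ with
$$J:=\min_{g\in B}(-\deg_ga)\ge1 .$$

Let $\nu\ge0$ be the order of vanishing of $a$ at $P$. Since $\tau$ is not $p$-integral, $f(\tau)\ne0$. Hence $a^{[i]}(P)=0$ for $i<\nu$, and $a^{[\nu]}(P)\ne0$.

Choose $g\in B$ attaining the minimum $J$. The series $x^{-J}a_g\in\mathbb Z[[x]]$ vanishes to order $\nu$ at the $p$-adic roots of $W_g$. So it is divisible by $W_g^\nu$ in $\mathbb Z_p[[x]]$, and its constant term is divisible by $p^\nu$. By (1), that term is a nonzero integer of absolute value at most $2T_0\rho^J$. Therefore
$$\nu\log p\le J\log(2T_0\rho).$$
For large $p_0$ this gives $2N\nu\le J/2$.

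By Lemma 3.2, $\deg_ga^{[\nu]}\le-J/2$ for all $g\in B$. Consequently
$$|a^{[\nu]}(P)|_v\le p^{-J/(2k)}\qquad\text{for every }v\mid p .$$
By Lemma 3.2 again, the left side of (5) for $u=a^{[\nu]}$ is at most $C_2^J$, where $C_2$ depends only on $T$. The product formula gives
$$1\le\bigl(C_2\,p^{-1/(2k)}\bigr)^J .$$
This is false if $p_0>C_2^{2k}$, which proves (ii).

*Step 4: the discriminant.* Let $P$ be the unique closed zero, and put $\beta=w^{[1]}(P)\in K$. It is nonzero because the zero is simple and $f(\tau)\neq0$. Put $\mathcal O=\mathcal O_K[1/(pL)]$. By Step 2, $R$ maps into $\mathcal O$. We show that $\beta$ lies in the different of $\mathcal O$, by the classical argument with the Noether different.

The ring $R$ is normal of dimension two, hence Cohen–Macaulay, hence projective over $\mathbb Z[t]$. Let $R^*\subset F$ be its trace dual. Then $fR^*\subset R$. It suffices to check this at height-one primes. Those not containing $f$ are unramified, and those containing $f$ have residue characteristic zero and so are tame.

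Choose a projective dual basis $a_i\in R$, $a_i^*\in R^*$, and put
$$\varepsilon=\sum_i a_i\otimes fa_i^*\in R\otimes_{\mathbb Z}R .$$
Its image in $R\otimes_{\mathbb Z[t]}R\subset F\otimes_{\mathbb Q(t)}F$ is $f$ times the idempotent of the diagonal.

For $z\in R$, write $z_1=z\otimes1$ and $z_2=1\otimes z$. It follows that
$$(z_1-z_2)\varepsilon=(t_1-t_2)\eta_z\qquad\text{for some }\eta_z\in R\otimes_{\mathbb Z}R .$$
Differentiating in the first variable shows that $\eta_z$ restricts to $f\,dz/dt$ on the diagonal. The ring $R\otimes_{\mathbb Z}R$ is a domain, because it is torsion-free and $X$ is geometrically integral. Hence
$$(z_1-z_2)\eta_w=(w_1-w_2)\eta_z .$$

Let $\sum y_i\otimes y_i'$ be the image of $\eta_w$ in $\mathcal O\otimes\mathcal O$. Since $w(P)$ is rational, this image is killed in $K\otimes K$ by $z_1-z_2$ for every $z\in K$. So, for an embedding $\sigma$ of $K$ into its Galois closure, $\sum y_i\sigma(y_i')$ equals $\beta$ if $\sigma$ is the inclusion, and $0$ otherwise. Therefore
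$$\beta y=\sum_iy_i\operatorname{Tr}_{K/\mathbb Q}(y_i'y)\qquad(y\in K).$$
Thus $\beta$ multiplies the inverse different of $\mathcal O$ into $\mathcal O$, as claimed.

By Lemma 3.2 and Step 2, $(pL^2)^{k+2N}\beta$ is a nonzero algebraic integer whose conjugates are bounded by some $C_3=C_3(k,T,p)$. The part of $|\Delta_K|$ prime to $pL$ divides its norm, and so is at most $C_3^n$.

For $\ell\mid pL$, every ramification index $e$ is at most $k$, by (4). The corresponding exponent of the different is at most $e-1+e\,v_\ell(e)\le ek$. Thus $v_\ell(\Delta_K)\le kn$. Altogether,
$$\operatorname{rd}K\le C_3\,(p\,T!)^k .\qquad∎$$

**This already proves that $E_n$ is bounded.** Given $n\ge\kappa$, choose a power of two $m$ with $\kappa\le n/m<2\kappa$. Write $n=dm+\alpha$ with $0\le\alpha<m$, and take $v$ from Lemma 4.2. The function
$$w=t^{d-\kappa}\bigl((A+1)t^\kappa+v\bigr)\in V_{2\kappa}$$
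has bounded norm. It has degree $d+1$ on $\alpha$ sheets and degree $d$ on the others. Proposition 5.1, applied with one fixed prime $p$, gives a field of degree $n$ with bounded root discriminant.

## 6. Signature and Galois group

We now prove the full theorem. Every signature is realized by some $S_n$-field, by weak approximation on the coefficients of a polynomial. So we may assume that $n$ exceeds any given constant. We choose further constants in the order $d_0,\ q,\ M,\ p$.

### 6.1. The function

Put $d_0=\max(200N,\,5\kappa+2)$. Two consecutive powers of two $m$ satisfy
$$d_0+3\le n/m<4(d_0+3).$$
Choose one for which $r_1/m$ is not an odd integer. Write
$$r_1=am+\alpha_1,\qquad r_2=bm+\alpha_2,\qquad0\le\alpha_1,\alpha_2<m,$$
and put $d=a+2b$. Then
$$dm\le n<(d+3)m,\qquad d_0<d<4(d_0+3).$$
In particular, $(a,b)$ ranges over a fixed finite set.

Put $k=\lfloor(d-1)/2\rfloor$, so that $k-5N\ge0.46(d+3)$. By Proposition 4.1, we can fix a prime $q>\max(9N,\,2A^2+1)$, independent of the signature, such that
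$$\bigl|V_k\bigl(\tfrac{q-1}2\bigr)\bigr|>q^{0.45n}.\tag{6}$$

Let
$$s=\prod_{i=1}^a(t-2\rho-i)\prod_{i=1}^b\bigl(t^2+(2\rho+i)^2\bigr).$$
Factor $s=s_0s_1s_2s_3$ into monic integer polynomials, where $s_1,s_2,s_3$ have the even degrees $\kappa$, $2\kappa$, $2\kappa+2$.

By Lemma 4.2, choose $v_1,v_2\in V_{\kappa+1}(A)$ with degree $\kappa+1$ on exactly $\alpha_1$ and $\alpha_2$ sheets respectively. Let $v_3\in V_{\kappa+1}(A)$ and $z\in V_{d-1}(q^2)$ be arbitrary for now. For an integer $M>A^4$ with $M\equiv A^2+1\pmod q$, put
$$w=s_0\,(Ms_1+v_1)(Ms_2+v_2^2)(Ms_3+v_3^2)+z .$$

Write $h_{i,g}=c_{g,\kappa+1}(v_i)$, an integer of absolute value at most $A$. The degrees of $w$ are
$$e_g=d+\mathbf 1_{h_{1,g}\ne0}+2\cdot\mathbf 1_{h_{2,g}\ne0},\qquad\text{so}\qquad\sum_ge_g=n .$$
Its leading coefficients $c_g$ do not depend on $z$. Each is a product of nonzero integers of absolute value at most $A^2$ and integers $M+c$ with $|c|\le A^2$. Hence $q$ does not divide $L=\operatorname{lcm}_g|c_g|$.

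### 6.2. The signature

**Lemma 6.1.** *If $M$ exceeds an absolute constant, then for all the above choices and every real $y$ with $|y|\le1$, the function $w-y$ has exactly $r_1$ real zeros and $2r_2$ nonreal zeros on $X(\mathbb C)$.*

*Proof.* Fix a sheet $g$. Put $W=w_g-y$ and $h_i=h_{i,g}$. By (1), uniformly for $|t|\ge2\rho$,
$$v_{i,g}(t)=h_it^{\kappa+1}+O(|t|^\kappa),\qquad z_g(t)-y=O(|t|^{d-1}).$$
As $M\to\infty$, we therefore have three limits:
$$\frac{W(t)}{M^3}\to s(t)\qquad(|t|>2\rho),$$
$$\frac{W(t)}{M^3t^d}\to1+h_2^2\zeta^2\qquad(t=M^{1/2}\zeta,\ \zeta\ne0),$$
$$\frac{W(t)}{M^3t^d(1+h_2^2t^2/M)}\to1+h_1\zeta\qquad(t=M\zeta,\ \zeta\ne0).$$
The convergence is uniform on compact sets, and uniform in $m$, $g$ and all our choices. The limit functions belong to a fixed finite set and have simple zeros.

By Rouché's theorem, for large $M$ there is exactly one zero of $W$ in a small disc about each limiting zero, at the corresponding scale. These discs are disjoint. Since $W$ has real coefficients, the zero is real exactly when the limiting zero is real. A point on the sheet is real exactly when its $t$-coordinate is real.

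Thus the sheet carries at least $a+\mathbf 1_{h_1\ne0}$ real zeros and at least $b+\mathbf 1_{h_2\ne0}$ conjugate pairs. Summing over the sheets gives $r_1$ real zeros and $r_2$ pairs. This accounts for all $n$ zeros. ∎

Fix such an $M$. All our functions $w$ now lie in $V_{k^*}(T^*)$ for absolute integer constants $k^*$ and $T^*$. Let $p_0$ be given by Proposition 5.1. For every prime $p\ge p_0$, the field
$$K=R_{\mathbb Q}/(pLw-1)$$
has signature $(r_1,r_2)$, and its root discriminant is bounded in terms of $p$.

Let $\mathcal G\subset S_n$ be the Galois group of its Galois closure. It remains to choose $v_3$, a bounded $p$, and $z$ so that $\mathcal G=S_n$.

### 6.3. An odd permutation

By Proposition 5.1(i) and the formula for the discriminant of a binomial,
$$\Delta_K\in\delta\,(pL)^{n-m}\,(\mathbb Q_p^\times)^2,\qquad
\delta=\prod_g(-1)^{(e_g-1)(e_g-2)/2}\,e_g^{e_g}\,c_g^{\,e_g-1}.\tag{7}$$
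The integer $\delta$ depends on neither $p$ nor $z$.

Some sheet $g_0$ has $e_{g_0}$ even. If $\alpha_1>0$, both parities occur. If $\alpha_1=0$, then $a$ is even by our choice of $m$, so every $e_g$ is even.

Compare two choices of $v_3$. The first is $v_3=0$. The second has degree $\kappa+1$ on the sheet $g_0$ alone, and it exists by Lemma 4.2 and transitivity on the sheets.

Passing from the first to the second multiplies $c_{g_0}$ by $(M+c)/M$ for some $0<c\le A^2$, and leaves the other $c_g$ unchanged. This ratio is not a rational square, because $M>c^2$ gives
$$(2M+c-1)^2<4M(M+c)<(2M+c)^2 .$$
Since $e_{g_0}-1$ is odd, one of the two choices makes $\delta$ a nonsquare. Fix that choice.

All prime factors of $\delta$ are at most $\max(k^*,T^*)$, so its square class lies in a fixed finite set. Each nonsquare integer is a nonresidue modulo infinitely many primes. We can therefore choose $p>\max(p_0,q)$, from a fixed finite set of primes, with $\left(\frac\delta p\right)=-1$.

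If $n-m$ is odd, (7) shows that $\Delta_K$ has odd valuation at $p$. If $n-m$ is even, it shows that $\Delta_K$ has the $p$-adic square class of $\delta$. In both cases $\Delta_K$ is not a square. Thus $\mathcal G\not\subset A_n$, for every choice of $z$.

### 6.4. A long prime cycle

Since $n$ is large, there is a prime $\lambda$ with $n/2<\lambda\le0.6n\le n-3$. We have $\lambda\ge4Nm+3$ and $\lambda>km\ge m$.

By Proposition 3.1(c) and quoted result 7, the function field of $R[1/f]/(q)$ has a place of degree $\lambda$. Places above $\infty$ or a root of $f$ have degree at most $m$. So this place gives a maximal ideal $\mathfrak Q$ of $R[1/f]$, with residue field $\mathbb F=\mathbb F_{q^\lambda}$.

The set $V_k(\frac{q-1}2)$ injects into $\mathbb F$. Indeed, a difference of two distinct elements has a nonzero coefficient of absolute value less than $q$, so it is nonzero modulo $q$. By Proposition 3.1(b), its reduction has at most $km<\lambda$ poles. It therefore cannot vanish at $\mathfrak Q$.

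By (6), the image $\mathcal A\subset\mathbb F$ of this set has $|\mathcal A|>|\mathbb F|^{3/4}$. We now use a standard sum–product argument, as in [HI]. For a nontrivial additive character $\psi$, Cauchy–Schwarz and orthogonality give
$$\Bigl|\sum_{u,u'\in\mathcal A}\psi(uu')\Bigr|\le|\mathcal A|\,|\mathbb F|^{1/2}.$$
So every element of $\mathbb F$ has at least
$$|\mathcal A|^8/|\mathbb F|-|\mathcal A|^4|\mathbb F|^2>0$$
representations as a sum of four products of two elements of $\mathcal A$. Consequently $V_{d-1}(q^2)$ maps onto $\mathbb F$. Since $q\nmid pL$, we can choose $z\in V_{d-1}(q^2)$ such that
$$pLw-1\in\mathfrak Q .$$

Let $\mathfrak P\subset\mathfrak Q$ be a prime of $R[1/f]$ minimal over $pLw-1$. It has height one. It is not the prime $(q)$, because the leading coefficients $pLc_g$ are prime to $q$. So $R[1/f]/\mathfrak P$ has characteristic zero, and its fraction field is $K$.

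A valuation ring of $K$ dominating the localization at $\mathfrak Q/\mathfrak P$ has residue field containing $\mathbb F_{q^\lambda}$. Thus some prime of $K$ has residue degree divisible by $\lambda$, and so $\lambda$ divides $|\mathcal G|$.

Since $\lambda>n/2$, an element of order $\lambda$ is a $\lambda$-cycle, and a transitive group containing it is primitive. Jordan's theorem gives $\mathcal G\supset A_n$. With §6.3, this gives $\mathcal G=S_n$.

The prime $p$ lies in a fixed finite set, so Proposition 5.1(iii) bounds $\operatorname{rd}K$ by an absolute constant. This proves the theorem. ∎
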